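\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{MainConj}{Conjecture}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Cons}[subsubsection]{Construction}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Fp}{F_{\mathfrak p}}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
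\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\Ha}{\mathrm{Ha}}

\title{Weil numbers and cusp forms on groups without Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an adjoint group over $\Q$ whose real points have discrete series. We prove that for cusp forms on $G$ of generic discrete series weight, the squares of the Satake parameters are Weil numbers at every odd unramified prime where $G$ splits. We deduce the Ramanujan conjecture at those primes where the form is ordinary. The results require no Hermitian structure and no auxiliary ramification, and they apply to the split groups of types $F_4$, $E_7$ and $E_8$. The proof divides the elliptic terms of the trace formula according to the position of the Cartan involution relative to a $p$-adic Weyl chamber. Each part is counted by a different moduli space of abelian varieties in characteristic $p$, and the parts are compared by means of partial Frobenius maps. We also prove a weak cyclic base change for these cusp forms.
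\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Weil number conjecture}
Let $G$ be a connected adjoint group over $\Q$ such that $G(\R)$ has a compact maximal torus, and let $\xi$ be an irreducible algebraic representation of $G_\CC$. An automorphic representation $\pi$ has \emph{weight} $\xi$ if $\pi_\infty$ is a discrete series representation with the infinitesimal character of $\xi$. If $G$ splits over $\Q_p$ and $\pi_p$ is unramified, then the Satake parameter of $\pi_p$ is a character $\chi\colon X_*\to\CC^\times$ of the cocharacter lattice, defined up to the Weyl group $W$.

For a power $q$ of $p$, a \emph{Weil $q$-number} is an algebraic number, integral over $\Z[\frac1p]$, all of whose complex absolute values are equal to $q^{m/2}$ for one integer $m$.

\begin{MainConj}\label{Conj}
If $\pi$ is cuspidal of weight $\xi$, then $\chi(\nu)$ is a Weil $p$-number for every $\nu\in X_*$.
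\end{MainConj}

This is the part of Arthur's conjectures \cite{ArthurConj} which says that the failure of temperedness is quantised; see \cite[\S2]{ClozelPC} and the introduction of \cite{CH}. We will prove it, up to a square, for all weights outside a set of density zero.

\subsubsection{}
Our concern is the case where $G(\R)$ is not compact. For $\operatorname{PGL}_2$ the conjecture is Deligne's theorem. The other cases known to us rest on finding $\chi$ in the cohomology of a Shimura variety, possibly after a transfer to another group; see for example \cite{ClozelPurity,KretShin} for classical groups and \cite{GrossSavin} for the use of theta lifts from $G_2$. Groups of types $F_4$ and $E_8$ have no Shimura varieties, and no transfer of their general cusp forms is available. Over function fields, shtukas exist for all groups and much stronger results are known \cite{CH,OpenAIRam,ArthurRam}.

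\subsection{Main results}
Let $X^*$ be the character lattice, $\rho$ the half sum of the positive roots, and $\|\cdot\|$ the norm given by the Killing form. Let $\Omega\subset X_*$ be the finite set consisting of the coroots and the $W$-conjugates of the non-empty sums of distinct fundamental coweights. We call $\xi$ \emph{regular} if its highest weight is regular, and \emph{generic} if its infinitesimal character $\Lambda$ satisfies
\[
|\langle\Lambda,\omega\rangle|>\|\rho\|\,\|\omega\|\qquad\text{for all }\omega\in\Omega .
\]
Generic weights are regular. The non-generic weights lie within bounded distance of finitely many hyperplanes.

\begin{mainThm}[Section \ref{Sec:ProofI}]\label{ThmI}
Let $\pi$ be a cuspidal automorphic representation of $G$ of weight $\xi$. Suppose that $\xi$ is generic, or that $\xi$ is regular and $\pi$ has a supercuspidal component. If $p$ is an odd prime at which $G$ is split and $\pi$ is unramified, then $\chi(\nu)^2$ is a Weil $p$-number for every $\nu\in X_*$.
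\end{mainThm}

Given an isomorphism $\CC\simeq\CC_p$, the \emph{slope} of $\pi_p$ is the element $\nu\mapsto v_p(\chi(\nu))$ of $X^*\otimes\Q$. We call $\pi$ \emph{ordinary} at $p$ if, for some such isomorphism, the slope is $W$-conjugate to $\pm\Lambda$.

\begin{mainThm}[Section \ref{Sec:ProofII}]\label{ThmII}
In the situation of Theorem \ref{ThmI}, suppose that the slope of $\pi_p$ has distance greater than $\|\rho\|$ from every root hyperplane. Then $\pi_p$ is tempered. In particular, $\pi_p$ is tempered if $\xi$ is generic and $\pi$ is ordinary at $p$.
\end{mainThm}

\begin{Rem}
Theorem \ref{ThmI} says that the real part of $\chi$ lies in $\frac14X^*$ and is invariant under $\operatorname{Aut}(\CC)$. Conjecture \ref{Conj} asks for $\frac12X^*$, and we do not obtain this. We also do not treat singular weights or construct Arthur's $\operatorname{SL}_2$.
\end{Rem}

\subsection{Elliptic terms and varieties over finite fields}
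Let $F$ be a totally real field in which $p$ is inert, with residue field $\mathbb F_q$. The trace of the Iwahori--Hecke operator attached to a regular $\nu\in X_*$ is a sum over elements $\gamma\in G(F)$ which are elliptic at infinity and have valuation $\nu$ at $p$. The valuation singles out a Weyl chamber for the centraliser of $\gamma$. Using this chamber, the Cartan involution at a real place $\tau$ becomes an element $\eps_\tau\in X_*/2X_*$. Let $N_\eps(\nu)$ be the part of the sum with given $\eps=(\eps_\tau)_\tau$.

We call a dominant $\lambda\in X_*$ \emph{separating} if the roots take distinct values on it. The main geometric result is the following.

\begin{mainThm}[Section \ref{Sec:ProofIII}]\label{ThmIII}
Let $\lambda$ be separating. There are an integer $r_\lambda$ and an open cone $\cC_\lambda\subset X_*\otimes\R$ containing $\lambda$, depending only on $G$ and $\lambda$, with the following property. Suppose that $[F:\Q]>r_\lambda$ and $\sum_\tau\eps_\tau\equiv\lambda\pmod 2$. Then there are a variety $X$ over some field $\mathbb F_{q^h}$, a lisse sheaf $\cL$ on $X$ of weight zero, and an action of $X_*$ on $H^*_c(X_{\overline{\mathbb F}_p},\cL)$ in which $h\lambda$ acts as the Frobenius, such that
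\[
N_\eps(\nu)=\sum_i(-1)^i\tr\bigl(\nu\mid H^i_c(X_{\overline{\mathbb F}_p},\cL)\bigr)
\]
for all but finitely many $\nu\in\cC_\lambda\cap X_*$.
\end{mainThm}

For modular curves, identities of this kind go back to Ihara \cite{Ihara}.

\subsection{An overview of the proof of Theorem \ref{ThmI}}
An element $\gamma$ as above determines a Hodge structure with complex multiplication on $\operatorname{Lie}G$, whose Hodge numbers are too spread out for it to come from an abelian variety. When $F$ has many real places, we can distribute the Hodge cocharacter among them and obtain an abelian variety with the same slopes at $p$. Different distributions become isogenous modulo $p$, as in the work of Helm \cite{Helm} (see also \cite{vHS}). The tensors that define $G$ then become endomorphisms of an abelian variety, and $X$ is the locus where these endomorphisms exist. This way of imposing an exceptional structure in characteristic $p$ is due to B\"ultel \cite{Bultel}. To count the points of $X$ we need a case of Milne's rationality conjecture \cite{Milne}. That conjecture is proved in \cite{OpenAIMilne}; we derive the case we need from a theorem of Kisin.

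For non-compact $G(\R)$ several classes $\sum_\tau\eps_\tau$ occur in the trace formula. They lead to different varieties, whose Frobenius maps point in different directions in $X_*$, and no single Hecke operator is a power of all of them. We therefore need the trace formula on a whole cone around $\lambda$. We obtain it from Varshavsky's theorem \cite{Varshavsky} and an estimate for the change of the Hasse invariant under isogenies. The estimate does not depend on $F$. Thus we can first choose finitely many $\lambda$ with overlapping cones, and then choose $F$. This proves Theorem \ref{ThmI} over all fields $F$ of large degree.

It remains to pass from $\Q$ to $F$. Labesse's base change for general groups \cite{Labesse} uses Steinberg components, which we do not have. We take $F$ cyclic of large prime degree. Then conjugacy classes match twisted conjugacy classes one by one, by a refinement of Kottwitz's argument \cite{KottwitzBC}, and no stabilisation is needed. The continuous spectrum is removed by the method of Lindenstrauss--Venkatesh \cite{LV}. This is the only place where the genericity of $\xi$ enters the proof.

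\subsection{Structure of the article}
Section \ref{Sec:Prelim} defines the sums $N_\eps$. Section \ref{Sec:Rational} describes the homomorphisms between reductions of CM abelian varieties. The variety $X$ is constructed in Section \ref{Sec:Variety}, and Theorem \ref{ThmIII} is proved in Section \ref{Sec:Partial}. Base change is the subject of Section \ref{Sec:BC}. Theorems \ref{ThmI} and \ref{ThmII} are deduced in Section \ref{Sec:Main}.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Conventions}
We write $\mathfrak g=\operatorname{Lie}G$ and $n=\dim G$. We fix an odd prime $p$ at which $G$ splits, a split model over $\Z_p$, and a split maximal torus $T_0$ contained in a Borel subgroup, so that $X_*=X_*(T_0)$. We identify $\CC$ with $\CC_p$ and write $k$ for the residue field of the latter. The letter $F$ denotes a totally real field of degree $r$ in which $p$ is inert. Its completion at $p$ is $\Fp$, with ring of integers $\cO$, and $q=p^r$.

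A \emph{cone} is a non-empty open subset of $X_*\otimes\R$ that is stable under positive scalars. A statement holds \emph{far out} in a cone if it holds for all but finitely many of its lattice points.

\begin{Lem}\label{Lem:Indep}
A linear combination of distinct characters of $X_*$ that vanishes far out in a cone is trivial.
\end{Lem}
\begin{proof}
It vanishes on a translate of a monoid that generates $X_*$, so Dedekind's lemma applies.
\end{proof}

\subsection{Hecke operators and the trace formula}\label{Sec:Hecke}
Let $I\subset G(\Fp)$ be the Iwahori subgroup, with volume $1$. For dominant $\nu$, let $u_\nu$ be the characteristic function of $I\nu(p)I$. An irreducible representation with $I$-fixed vectors is a subquotient of the normalised induction of an unramified character, which we again call its Satake parameter. The $u_\nu$ commute, and their joint eigenvalues on the $I$-fixed vectors have the form $q^{\langle\rho,\nu\rangle}\chi(\nu)$, where $\chi$ is a $W$-conjugate of the Satake parameter \cite{Casselman}.

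\begin{Lem}\label{Lem:NormalForm}
Let $\nu$ be regular dominant and let $\theta\in\operatorname{Gal}(\Fp/\Q_p)$, possibly $\theta=1$. Every element of $I\nu(p)I$ has the form $jt\theta(j)^{-1}$ with $j\in I$ and $t\in\nu(p)T_0(\cO)$, and the coset $jT_0(\cO)$ is unique.
\end{Lem}
\begin{proof}
The norm of $t$ has regular valuation, so its centraliser is $T_0$ and it is not conjugate to any other element of $T_0$ of the same valuation. Hence the map $I\times^{T_0(\cO)}\nu(p)T_0(\cO)\to I\nu(p)I$ is injective. Its Jacobian has absolute value $q^{\langle2\rho,\nu\rangle}$, which is the volume of $I\nu(p)I$. The image is thus compact of full measure.
\end{proof}

A compact open subgroup of a linear group over the prime-to-$p$ finite ad\`eles is \emph{small} if it stabilises a lattice and acts trivially on it modulo an integer $\geq3$ prime to $p$. Let $K^p\subset G(\A^p_{F,f})$ be small, and let $\xi$ be an irreducible representation of $(\Res_{F/\Q}G)_\CC$. For regular dominant $\nu$, put
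\[
N(\nu)=\sum_{(\gamma,g)}\tr\xi^\vee(\gamma).
\]
The sum is over the finitely many $G(F)$-orbits of pairs in which $\gamma\in G(F)$ is elliptic at all real places and $g\in G(\A_{F,f})/K^pT_0(\cO)$ satisfies $g^{-1}\gamma g\in K^p\times\nu(p)T_0(\cO)$.

\begin{Prop}[Arthur]\label{Prop:Arthur}
If $F\neq\Q$ and $\xi$ is regular, then there is a constant $c\neq0$ such that
\[
\sum_\Pi m(\Pi)\tr\bigl(u_\nu\mid\Pi_f^{K^pI}\bigr)=c\,N(\nu)
\]
for all regular dominant $\nu$. Here $\Pi$ runs over the discrete automorphic representations of $G(\A_F)$ of weight $\xi$, and $m(\Pi)$ is the multiplicity.
\end{Prop}
\begin{proof}
Apply \cite[Theorem 6.1 and Corollary 6.2]{ArthurL2} to $\Res_{F/\Q}G$. That formula writes the left side as a sum over the Levi subgroups $M$ for which $(M/A_M)(\R)$ has a compact maximal torus, where $A_M$ is the $\Q$-split centre. Since $F\ne\Q$, only $M=\Res_{F/\Q}G$ occurs. By Lemma \ref{Lem:NormalForm}, each class $\gamma$ that contributes has a torus $T$ as its centraliser. Its contribution is the product of $\operatorname{vol}(T(F)\backslash T(\A_{F,f}))$, the trace $\tr\xi^\vee(\gamma)$, and the orbital integral of $1_{K^p}\otimes u_\nu$. By the same lemma and the smallness of $K^p$, these contributions add up to $N(\nu)$.
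\end{proof}

\subsection{CM points}\label{Sec:CM}
Fix an ordinary elliptic curve $A_0$ over $\mathbb F_p$, with canonical lift $\tilde A_0$ and endomorphism algebra $E_0$. Put $E=E_0F$, and let $\fP$ be the prime of $E_0$, or of $E$, such that $A_0[\fP^\infty]$ is \'etale. Then $E_\fP=\Fp$. Let $\Sigma$ be the set of embeddings $\tau\colon E\to\CC$ that induce $\fP$. It is in bijection with the real places of $F$, and each $\tau$ extends to $E_\fP$. We fix $\tau_0\in\Sigma$ and put
\[
\bA=(E\otimes\A^p_f)\times E_\fP .
\]
For an $E$-vector space $V$ we write $V_\fP=V\otimes_EE_\fP$ and $V_\tau=V\otimes_{E,\tau}\CC$.

Give $V_0=\mathfrak g\otimes_\Q E$ the Hermitian form that extends the negative of the Killing form, and let
\[
H=G_F\times\Un(1)\subset\Un(V_0).
\]
The subgroup $G\times\mathbb G_m\subset\GL(\mathfrak g)$ is reductive and contains the scalars. It is therefore the centraliser of a finite family $s$ of endomorphisms of $\mathfrak g^{\otimes d}$, for some $d$ depending only on $G$ \cite[Proposition 3.1]{DeligneHodge}. We take $s$ to be closed under adjoints. Then $H$ is the centraliser of $s$ in $\Un(V_0)$. Over $\Fp$ we identify $\Un(V_0)$ with $\GL(V_{0,\fP})$ and put $T_H=T_0\times\mathbb G_m$. Choose a small level $K^p_H=K^p\times K_1^p$ for $H$, and put $K_H=K_H^p\times T_H(\cO)$.

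\begin{Def}
A \emph{CM point} is an isomorphism class of tuples $(V,s_V,\bar\eta,T)$, where
\begin{enumerate}
\item $V$ is a Hermitian space over $E$ and $s_V$ is a family of endomorphisms of $V^{\otimes d}$;
\item $\bar\eta$ is a $K_H$-orbit of isomorphisms $\eta\colon V_0\otimes\bA\to V\otimes\bA$ that carry $s$ to $s_V$ and are isometric away from $p$;
\item $T$ is a maximal torus of $\operatorname{Aut}(V,s_V)$, compact at all real places, such that $\eta$ carries $T_H$ to $T_{\Fp}$.
\end{enumerate}
Through $\eta$, the elements of $X_*$ act on $V_\fP$ and hence on each $V_\tau$. The CM point has \emph{type} $\eps\in(X_*/2X_*)^\Sigma$ if $\langle x,\eps_\tau(-1)y\rangle$ is positive definite on $V_\tau$ for every $\tau$.
\end{Def}

For $\nu\in X_*$, let $[\nu]$ be the permutation of the CM points that replaces $\eta$ by $\eta\,\nu(p)^{-1}$. At a fixed point of $[\nu]$ there is an element $\gamma\in T(F)$ with $\eta^{-1}\gamma\eta\in\nu(p)K_H$. It is unique because the level is small. We define
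\[
N_\eps(\nu)=\sum\tr\xi^\vee(\gamma),
\]
where the sum is over the fixed points of type $\eps$, and $\xi$ is extended trivially to $\Un(1)$.

Choose a compact maximal torus of $G(\R)$. Since $G$ is adjoint, this torus contains a Cartan involution $e_\infty$. Let $\mathcal S$ be the set of $e\in X_*/2X_*$ for which $e(-1)$ is conjugate to $e_\infty$ in $G(\CC)$.

\begin{Lem}\label{Lem:Types}
There is a constant $c'>0$ such that $c'N(\nu)=\sum_{\eps\in\mathcal S^\Sigma}N_\eps(\nu)$ for all regular dominant $\nu$.
\end{Lem}
\begin{proof}
The fixed points with $(V,s_V)\simeq(V_0,s)$ contribute $c'N(\nu)$, where $c'$ is the class number of $\Un(1)$ at our level. The form $\langle x,e_\infty y\rangle$ is positive definite and the compact maximal tori of $G(\R)$ are conjugate, so each of these points has a type in $\mathcal S^\Sigma$. The type is clearly unique.

Conversely, suppose that $\eps\in\mathcal S^\Sigma$ is the type of a CM point. Twist $(V_\tau,s_V)$ by the cocycle $\eps_\tau(-1)$, and $(V_{0,\tau},s)$ by $e_\infty$. Both twists are positive definite. The Galois cohomology of a compact real group is the set of conjugacy classes of its elements of square $1$ \cite[III.4.5]{Serre}, and only the identity preserves definiteness. So the two twists are isomorphic. The two involutions are conjugate over $\CC$, hence in the compact group. Therefore the $H$-torsor defined by $(V,s_V)$ is trivial at the real places. It is trivial at the finite places by (2), so it is trivial by the Hasse principle for $\Un(1)$ and for adjoint groups \cite[Theorem 6.22]{PR}.
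\end{proof}

\section{Reductions of CM abelian varieties}\label{Sec:Rational}

In this section we construct a rational structure on the Tate modules of certain CM abelian varieties. It commutes with tensor products and is preserved by all homomorphisms in characteristic $p$.

\subsection{Hodge structures and their realisations}
Let $L\supset E$ be a CM field, Galois over $F$, in which $\fP$ splits completely. Put $\Gamma=\operatorname{Gal}(L/E)$ and let $L^+$ be the maximal real subfield. We fix a place $w\mid\fP$ of $L$ and use it to extend each $\tau\in\Sigma$ to $L$. The real places of $L^+$ are then the $\tau\circ g$ with $g\in\Gamma$.

Let $U$ be the $F$-torus of elements of $L$ of norm $1$ over $L^+$, so that $U_E=\Res_{L/E}\mathbb G_m$. The place $w$ gives a cocharacter of $U$ over $\Fp$. If $T$ is an $F$-torus that is compact at infinity and split by $L$, then every cocharacter of $T_{\Fp}$ is the image of this one under a unique homomorphism $U\to T$. Every $F$-torus that is compact at infinity and split at $p$ is split by some such $L$.

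\subsubsection{}
Let $\cV_L$ be the tensor category of representations of $U_E^\Sigma$. An object is an $E$-vector space $V$ with commuting actions $\varrho_\tau$ of $U_E$. We write $\mu_\tau$ for the cocharacter of $\GL(V_\fP)$ given by $\varrho_\tau$, and $\varrho=\prod_\tau\varrho_\tau$. Letting $z\in\CC^\times$ act on $V_\tau$ by $\mu_\tau(z/\bar z)$ makes $V$ a Hodge structure.

We call $V$ \emph{effective} if every $\mu_\tau$ has weights in $\{0,1\}$. In this case $V\otimes_{E_0}H_1(\tilde A_0(\CC),\Q)$ is the homology of a CM abelian variety up to isogeny. We denote its reduction to $k$ by $A_V$. A Hermitian form preserved by the $\varrho_\tau(U)$ defines a polarisation if $\langle x,\mu_\tau(-1)y\rangle$ is positive definite on each $V_\tau$.

\subsubsection{}
Let $A$ be an abelian variety over $k$ with an action of $E$. Let $D(A)$ be the $\tau_0$-component of the covariant isocrystal of $A[\fP^\infty]$, normalised so that \'etale groups have slope $0$. Let $\phi$ be the $r$th power of Frobenius on it. We put
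\[
\omega^p(A)=\Hom_{E_0}\bigl(H_1(A_0,\A^p_f),H_1(A,\A^p_f)\bigr),\qquad
\omega_p(A)=\bigoplus_{a\in\Z}D(A)^{\phi=p^{-a}},
\]
and $\omega(A)=\omega^p(A)\times\omega_p(A)$. This is an $\bA$-module, graded at $\fP$.

For effective $V$ we have $\omega^p(A_V)=V\otimes\A_f^p$. An open subgroup of the inertia group at $p$ acts on $V_\fP$ through $\prod_\tau\mu_\tau\circ\kappa_\tau$, where $\kappa_\tau$ is the $\cO^\times$-valued Lubin--Tate character attached to $\tau$. We trivialise $A_0[\fP^\infty]$ and choose a crystalline period for each $\kappa_\tau$ on which $\phi$ acts by $p^{-1}$. The comparison theorem then identifies $\omega_p(A_V)$ with $V_\fP$, graded by $\sum_\tau\mu_\tau$. Thus
\[
\omega(A_V)=V\otimes_E\bA ,
\]
functorially in $V$ and compatibly with tensor products.

\subsection{The rational structure}

\begin{Prop}\label{Prop:Flat}
There are elements $c_\tau\in(L\otimes_E\bA)^\times$, with $c_{\tau_0}=1$, that have the following properties.
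\begin{enumerate}
\item For $\tau\ne\tau_0$, the prime-to-$p$ part of $c_\tau\bar c_\tau$ is an element of $L^+$ that is negative exactly at $\tau$ and $\tau_0$.
\item For $V\in\cV_L$, put $V^\flat=\prod_\tau\varrho_\tau(c_\tau)V\subset V\otimes\bA$. If $V$ and $V'$ are effective, then $\omega$ identifies $\Hom^0_E(A_V,A_{V'})$ with the space of $E$-linear maps $V^\flat\to V'^\flat$ that commute with $\varrho$.
\end{enumerate}
\end{Prop}

Note that $(V\otimes V')^\flat=V^\flat\otimes V'^\flat$. We will use the following result \cite[Corollary 2.3.2]{KisinPoints}. Let $x$ be a $k$-point of the integral canonical model of a Shimura variety of Hodge type, with group $\mathbf G$ unramified at $p$. Let $I_x$ be the $\Q$-group of self-quasi-isogenies that fix the $\ell$-adic and crystalline tensors. Then $I_x\otimes\Q_\ell$ is the centraliser in $\mathbf G_{\Q_\ell}$ of a sufficiently divisible power of Frobenius.

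\begin{proof}
For $\Phi\subset\Sigma\times\Gamma$, let $L_\Phi$ be the space $L$ on which $\varrho_\tau(a)$ acts by $\prod_{(\tau,g)\in\Phi}g(a)$. Write $A_\Phi$ for $A_{L_\Phi}$. If $V$ is effective, then $V\otimes_EL$ is a direct sum of such lines. So it suffices to prove (2) for $L$-linear maps between them.

By the Shimura--Taniyama formula and Tate's theorem, $\Hom_L^0(A_\Phi,A_\Psi)$ vanishes unless $\Phi$ and $\Psi$ have equally many elements over each $g\in\Gamma$. This is also the condition for $\varrho$ to be the same on $L_\Phi$ and $L_\Psi$. When it holds, the image of $\Hom_L^0(A_\Phi,A_\Psi)$ in $L\otimes\bA$ is a line $c(\Phi,\Psi)L$, with $c(\Phi,\Psi)\in(L\otimes\bA)^\times/L^\times$. These classes are multiplicative under composition.

\textbf{Step 1.} Let $\Phi=\{(\tau,g)\}$ and $\Psi=\{(\tau',g)\}$ with $\tau\ne\tau'$, and let $\Xi$ be disjoint from both. We claim that
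\begin{equation}\label{Eq:Square}
c(\Phi\cup\Xi,\Psi\cup\Xi)=c(\Phi,\Psi).
\end{equation}
Choose polarisations of $L_\Phi$, $L_\Psi$ and $L_\Xi$ by $L$-Hermitian forms, and put $P=L_\Phi\oplus L_\Psi$. The $\Q$-group $\mathbf G=\Un(P)\times\Un(L_\Xi)\times E_0^\times$ is unramified at $p$. Its action on
\[
\bigl(P\oplus(P\otimes_LL_\Xi)\oplus E_0\bigr)\otimes_{E_0}H_1(\tilde A_0(\CC),\Q)
\]
defines a Shimura datum of Hodge type with a special point. Let $x$ be the reduction of this point. Since $A_\Phi$ and $A_\Psi$ are $L$-linearly isogenous, a power of Frobenius is central in $\mathbf G$. So $I_x\otimes\Q_\ell=\mathbf G_{\Q_\ell}$, and some element of $\operatorname{Lie}I_x$ has a non-zero component $A_\Phi\to A_\Psi$. In every realisation this element lies in $\operatorname{Lie}\mathbf G$, so its actions on $P$ and $P\otimes L_\Xi$ differ by a scalar. Its component $A_{\Phi\cup\Xi}\to A_{\Psi\cup\Xi}$ is therefore given by the same element of $L\otimes\bA$. This proves \eqref{Eq:Square}.

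\textbf{Step 2.} Let $c_\tau$ represent $c(\{(\tau_0,1)\},\{(\tau,1)\})$. The map $g\colon L\to L$ is an isomorphism $L_{\{(\tau,1)\}}\to L_{\{(\tau,g)\}}$ in $\cV_L$, so
\[
c(\{(\tau,g)\},\{(\tau',g)\})=g(c_{\tau'}/c_\tau).
\]
We pass from a general $\Phi$ to $\Psi$ by moving one element at a time. By \eqref{Eq:Square},
\[
c(\Phi,\Psi)=\prod_{(\tau,g)\in\Psi}g(c_\tau)\prod_{(\tau,g)\in\Phi}g(c_\tau)^{-1},
\]
which is (2).

\textbf{Step 3.} A polarisation of $L_{\{(\tau,1)\}}$ has the form $b_\tau x\bar y$, where $b_\tau\in L^+$ is negative exactly at $\tau$. The quasi-isogeny $f$ with realisation $c_\tau$ satisfies $f^\dagger f=c_\tau\bar c_\tau b_\tau/b_{\tau_0}$. By the positivity of the Rosati involution, this is a totally positive element of $L^+$. This gives (1).
\end{proof}

\begin{Lem}\label{Lem:Signs}
A Hermitian form on $V\in\cV_L$ that is preserved by all $\varrho_\tau(U)$ takes values in $E$ on $V^\flat$. Identify $V$ with $V^\flat$ by $\prod_\tau\varrho_\tau(c_\tau)$. On each joint weight space in $V_\tau$, the two forms differ by a real factor. Its sign is $\mu_\tau(-1)$ if $\tau\neq\tau_0$, and $\prod_{\tau'\ne\tau_0}\mu_{\tau'}(-1)$ if $\tau=\tau_0$.
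\end{Lem}
\begin{proof}
The adjoint of $\varrho_{\tau'}(a)$ is $\varrho_{\tau'}(\bar a)$, so the new form is $\langle x,\prod_{\tau'}\varrho_{\tau'}(c_{\tau'}\bar c_{\tau'})y\rangle$. On a weight space in $V_\tau$, the operator $\varrho_{\tau'}(a)$ is a scalar $\prod_g\tau(ga)^{m_g}$, where $m_1$ is the weight of $\mu_{\tau'}$. Now apply Proposition \ref{Prop:Flat}(1).
\end{proof}

For $\lambda\in X_*$, we call \emph{type $\lambda$} the type which is $\lambda$ at $\tau_0$ and $0$ elsewhere.

\begin{Cor}\label{Cor:Sum}
If $\sum_\tau\eps_\tau\equiv\lambda\pmod2$, then $N_\eps(\nu)=N_\lambda(\nu)$.
\end{Cor}
\begin{proof}
Choose lifts $\mu_\tau\in X_*$ of the $\eps_\tau$. At a CM point whose torus $T$ is split by $L$, they define homomorphisms $\varrho_\tau\colon U\to T$. Since $T$ commutes with $s_V$, the tuple $(V^\flat,s_V,\bar\eta,T)$ is again a CM point. By Lemma \ref{Lem:Signs}, this is a bijection from such points of type $\eps$ to such points of type $\lambda$. It commutes with $[\nu]$ and preserves $\gamma$. Now let $L$ grow.
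\end{proof}

\section{A variety of CM points}\label{Sec:Variety}

We fix a separating $\lambda$ and an even integer $m$ larger than all $|\langle\alpha,\lambda\rangle|$, where $\alpha$ runs over the roots. The cocharacter $\tl=(\lambda,m)$ of $T_H$ grades $V_{0,\fP}$ with weights in $[0,2m]$. Let $n_j$ be the dimension of the part of weight at least $j$, and fix a graded lattice $\mathcal T_0\subset V_{0,\fP}$. In this section and the next we assume that
\[
r>r_\lambda:=2md .
\]

\subsection{Unitary Shimura varieties}
Choose distinct $\tau_{ij}\in\Sigma$ for $1\le i\le d$ and $1\le j\le 2m$. Let $Y_i$ be the Hermitian space over $E$ that is isomorphic to $V_0$ at the finite places, has signature $(n-n_j,n_j)$ at $\tau_{ij}$, and is positive definite at the other real places. It exists because $\sum_jn_j=nm$ is even, as is the number of negative signs of $V_0$ at each real place. Choose a small $K'\subset\Un(V_0)(\A^p_{F,f})$ whose intersection with $H(\A^p_{F,f})$ is $K_H^p$.

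Let $S_i$ be the moduli scheme over $\cO$ of abelian schemes $A_i$ up to prime-to-$p$ isogeny, with an action of $\cO_{E,(p)}$ of this signature, a prime-to-$p$ polarisation, and a $K'$-orbit of isometries $V_0\otimes\A_f^p\simeq\omega^p(A_i)$. It is smooth \cite[\S5]{KottwitzPoints}, and it is proper because $Y_i$ is definite at some place \cite[Theorem 5.3.3.1]{Lan}. Its complex points form the locally symmetric space of $\Un(Y_i)$.

\subsubsection{}
After an unramified base change, $S=\prod_iS_i$ is open and closed in an integral canonical model for the group $\prod_i\Un(Y_i)\times E_0^\times$. Because the $\tau_{ij}$ are distinct, the representation
\[
(Y_1\otimes_E\dots\otimes_EY_d)\otimes_{E_0}H_1(\tilde A_0(\CC),\Q)
\]
has the Hodge type of an abelian variety. By \cite[\S2.3]{KisinModels}, the corresponding abelian scheme extends to an abelian scheme $B$ over $S$, and its Hodge tensors extend to $\ell$-adic and crystalline tensors (see also \cite[\S1.3]{KMPS}). On the special fibre we obtain isomorphisms
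\begin{equation}\label{Eq:Tensor}
\omega^p(B)=\bigotimes_i\omega^p(A_i),\qquad D(B)=\bigotimes_iD(A_i).
\end{equation}
They are defined over a finite field. At each point they agree with the isomorphisms given by the comparison theorems for any lift to characteristic zero.

\subsubsection{}\label{Sec:Ordinary}
Let $C_i\subset S_{i,k}$ be the $\mu$-ordinary locus, which is open and dense, and put $C=\prod_iC_i$. We recall the following facts from \cite{Moonen}.

At a point of $C_i$, the group $A_i[\fP^\infty]$ is a product of $p$-divisible $\cO$-modules of $\cO$-height one. There is one factor for each weight $a$ of $\tl$, counted with multiplicity, and its Lie algebra has type $\{\tau_{i1},\dots,\tau_{ia}\}$. Each factor has a unique lift. The product of these lifts defines the \emph{canonical lift} $\tilde A_i$, to which all $E$-linear endomorphisms extend. Over $C_i$ the $p$-divisible group has a slope filtration. So $\omega_p(A_i)$ is a graded local system, with a graded lattice $\mathcal T_i$ coming from the Dieudonn\'e module. At each point, $\mathcal T_i$ determines $A_i[\fP^\infty]$ within its isogeny class.

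\subsection{The construction}

\begin{Cons}
Let $X$ be the reduced scheme over $C$ that classifies $E$-linear quasi-isogenies $\alpha_i\colon A_1\to A_i$, with $\alpha_1=1$, and families $s_B$ of $E$-linear quasi-endomorphisms of $B$, subject to the following condition. At each geometric point there is an isomorphism $\eta\colon V_0\otimes\bA\to\omega(A_1)$, graded at $\fP$, such that
\begin{enumerate}
\item $\alpha_i\eta$ belongs to the level structure of $A_i$ and carries $\mathcal T_0$ to $\mathcal T_i$;
\item $\bigotimes_i\alpha_i\eta$ carries $s$ to $s_B$.
\end{enumerate}
\end{Cons}

The centraliser of $\tl$ in $H$ is $T_H$, so these $\eta$ form one $K_H$-orbit. Their prime-to-$p$ parts form a $K_H^p$-torsor over $X$.

\begin{Lem}
The scheme $X$ exists and is finite over $C$.
\end{Lem}
\begin{proof}
By \eqref{Eq:Tensor} and Section \ref{Sec:Ordinary}, the conditions bound the denominators of $\alpha_i^{\pm1}$ and $s_B$ away from $p$ and at $\fP$. They also imply that $\alpha_i^\dagger=\alpha_i^{-1}$ and that $s_B$ is closed under adjoints, which bounds the denominators at $\bar\fP$. The Rosati norms are determined by the $\ell$-adic realisations. Homomorphisms of bounded Rosati norm form a finite scheme over $C$. On this scheme the existence of $\eta$ is an open and closed condition, since all the realisations are local systems.
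\end{proof}

We call a point of $X(k)$ \emph{$L$-split} if the Hodge structures
\[
V_i=\Hom_{E_0}\bigl(H_1(\tilde A_0(\CC),\Q),H_1(\tilde A_i(\CC),\Q)\bigr)
\]
of its canonical lifts come from $\cV_L$. We call a CM point $L$-split if $L$ splits its torus.

\begin{Prop}\label{Prop:Points}
Every point of $X(k)$ is $L$-split for some $L$. For each $L$, the $L$-split points of $X(k)$ are in bijection with the $L$-split CM points of type $\lambda$, by $(V,s_V,\bar\eta)=(V_1^\flat,s_B,\bar\eta)$.
\end{Prop}
\begin{proof}
Let $x\in X(k)$. Let $\varpi$ be the Frobenius of $A_1$ divided by that of $A_0$, over a large finite field. Then $\varpi^{\otimes d}$ commutes with $s_B$, and $\varpi$ preserves the grading. So $\eta^{-1}\varpi\eta\in T_H(\Fp)$, and the eigenvalues of $\varpi$ lie in $E_\fP$. Thus $E[\varpi]$ is a product of CM fields in which $\fP$ splits completely. This algebra acts on each $\tilde A_i$, and $E[\varpi]\otimes_EE_\fP$ contains the projectors of the grading. By Section \ref{Sec:Ordinary}, the Hodge structure $V_i$ is given by the rule
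\begin{equation}\label{Eq:Spread}
\mu_{\tau_{ij}}\text{ has weight $1$ in degrees $\ge j$ and weight $0$ in degrees $<j$},
\end{equation}
the other $\mu_\tau$ being trivial. Hence $x$ is $L$-split as soon as $L$ splits $E[\varpi]$.

Now let $x$ be $L$-split. Using the canonical lift of $x$, we see that $B_x=A_{V_1\otimes\dots\otimes V_d}$. By Proposition \ref{Prop:Flat}, the $\alpha_i$ identify each $V_i^\flat$ with $V=V_1^\flat$, and $s_B$ is a family of endomorphisms of $V^{\otimes d}$ that commute with $\varrho$. By Lemma \ref{Lem:Signs}, the polarisation gives a Hermitian form on $V$. It is positive definite at $\tau\ne\tau_0$, and $\langle x,\lambda(-1)y\rangle$ is positive definite at $\tau_0$; here we use that $m$ is even.

The homomorphism $\varrho\colon U\to\operatorname{Aut}(V,s_B)$ induces the regular cocharacter $\tl$, so its centraliser $T$ is a maximal torus. It preserves the definite forms above, so it is compact at infinity. The absolute Galois group of $L$ fixes $\tl$, and hence fixes every root, because $\lambda$ is separating. We have obtained an $L$-split CM point of type $\lambda$.

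Conversely, start from such a CM point. The $E$-algebra $R$ generated by $T(F)$ in $\operatorname{End}(V)$ is a product of CM fields split by $L$. For each $i$, the rule \eqref{Eq:Spread} defines homomorphisms $\varrho_\tau$ from $U$ to the unitary group of $R$. Put
\[
V_i=\prod_\tau\varrho_\tau(c_\tau)^{-1}V .
\]
This is an effective object with $V_i^\flat=V$, and it is polarised by Lemma \ref{Lem:Signs}. The orbit $\bar\eta$ gives a level structure and a graded lattice at $\fP$, and we take the dual lattice at $\bar\fP$. The resulting $\fP$-divisible group is a product of modules of $\cO$-height one. So we have the canonical lift of a point of $C_i$. By Proposition \ref{Prop:Flat}, the identity of $V$ and the family $s_V$ come from unique $\alpha_i$ and $s_B$. The two constructions are inverse to each other.
\end{proof}

\subsubsection{}\label{Sec:Frobenius}
The $q$-Frobenius isogeny of $A_i$, divided by that of $A_0$, respects the polarisations and the level structures. It pulls the lattice of $A_i^{(q)}$ back to $\phi(\mathcal T_i)=\tl(p)^{-1}\mathcal T_i$. Choose $h$ so divisible that $X$, its torsor and \eqref{Eq:Tensor} are defined over $\mathbb F_{q^h}$, and that the scalar $p^{mh}$ at $\fP$ is trivial in the class group of $\Un(1)$. Then the Frobenius of $X$ corresponds to $[h\lambda]$ under Proposition \ref{Prop:Points}.

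Choose $\ell\neq p$ and an isomorphism $\overline\Q_\ell\simeq\CC$. The torsor and $\xi$ define a lisse sheaf $\cL$ on $X$, normalised so that Frobenius acts at a fixed point by $\xi^\vee(\gamma)$. The element $\gamma$ lies in a compact subgroup at every place other than $p$. So the eigenvalues of $\xi^\vee(\gamma)$ are Weil numbers of weight $0$. By Deligne's theorems on weights and integrality \cite[\S3.3]{WeilII}, the Frobenius eigenvalues on $H^*_c(X_k,\cL)$ are Weil $q^h$-numbers.

\section{Partial Frobenius maps}\label{Sec:Partial}

\subsection{The action of the cocharacter lattice}
Since $\lambda$ is separating, each $\nu\in X_*$ has a single weight on each graded piece of $V_{0,\fP}$. We call $\nu$ \emph{monotone} if this weight is a non-decreasing function of the degree.

For monotone $\nu$ there is a morphism $f_\nu\colon C\to C$ that replaces each $\mathcal T_i$ by $\nu(p)^{-1}\mathcal T_i$ and makes the dual change at $\bar\fP$. Indeed, up to a scalar, this is a succession of quotients by the $p$-torsion of a step of the slope filtration. These morphisms commute, and each of them divides a power of Frobenius. They are therefore finite universal homeomorphisms, and they generate an action $u\mapsto f_u$ of $X_*$ on the perfection of $C$. The map $f_\lambda$ is the $q$-Frobenius, up to an automorphism that does not change the $p$-divisible groups.

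Consider the pairs $(x,x')\in X\times X$ that lie over the graph of $f_\nu$, and for which the $\alpha_i$ and $s_B$ correspond under the induced isomorphisms of the $\omega^p$. They form an open and closed subscheme of the fibre product. By Proposition \ref{Prop:Points}, its $k$-points form the graph of $[\nu]$, so both projections to $X$ are finite and bijective. The two pullbacks of $\cL$ are identified. We get an action of $X_*$ on $H^*_c(X_k,\cL)$, in which $h\lambda$ acts as the Frobenius.

\subsection{Hasse invariants under isogenies}
We recall the $\mu$-ordinary Hasse invariants of Goldring--Nicole \cite{GN}. Fix $i$ and $j$ with $0<n_j<n$. Over the perfection of $S_k$, let $M$ be the $(n-n_j)$th exterior power of the $\tau_0$-component of the contravariant Dieudonn\'e module of $A_i[\fP^\infty]$. The $r$th power of Frobenius on $M$ is a composite of $r$ maps, whose elementary divisors are given by the signature. Divide each of these maps by its smallest elementary divisor, and let $\psi\colon M\to M$ be the composite.

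The factor at $\tau_{ij}$ has rank one modulo $p$. So $\psi$ modulo $p$ factors through a line bundle, and locally its matrix is $ba$, where $a$ is a row and $b$ is a column. The Hasse invariant is the section $\Ha_{ij}=a\,b^{(q)}$ of a line bundle. It is non-zero exactly where $\psi$ has slope $0$, so $C$ is the locus where no $\Ha_{ij}$ vanishes.

For $u\in X_*\otimes\R$, put $|u|=\max_\alpha|\langle\alpha,u\rangle|$.

\begin{Lem}\label{Lem:Hasse}
Let $R$ be a perfect valuation ring of rank one over $k$, with valuation $v$. Let $u\in X_*$, and let $x,x'\in S(R)$ have generic points in $C$ that satisfy $x'=f_u(x)$. Then
\[
v(\Ha_{ij}(x'))\ \geq\ q^{-4n|u|-2}\,v(\Ha_{ij}(x)).
\]
\end{Lem}
\begin{proof}
Put $t=\Ha_{ij}(x)$ and $t'=\Ha_{ij}(x')$, and let $M$ and $M'$ be the corresponding modules over the Witt vectors of $R$. The quasi-isogeny between the generic fibres and its inverse become homomorphisms after multiplication by $p^{|u|}$. These homomorphisms extend over $R$. Hence $p^eM\subset M'\subset p^{-e}M$ with $e=n|u|$, compatibly with $\psi$.

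For $l\geq2$, the matrix of $\psi^l$ modulo $p$ is
\begin{equation}\label{Eq:Iterate}
b\;t^{1+q+\dots+q^{l-2}}\;a^{(q^{l-1})}.
\end{equation}
In particular $\psi^2M\subset(p,[t])M$, and by induction $\psi^{2l}M\subset(p^l,[t])M$. It follows that
\[
p^{2e}\psi^{2l}M'\subset(p^l,[t])M'.
\]
The module $M'/[t]M'$ has no $p$-torsion. Taking $l=2e+1$, we get $\psi^{4e+2}M'\subset(p,[t])M'$.

On the other hand, let $a'$ and $b'$ be the row and the column for $x'$, and let the valuation of a matrix be the least valuation of an entry. Then $v(a')+qv(b')\le v(t')$. By \eqref{Eq:Iterate}, the matrix of $\psi^{4e+2}$ on $M'/p$ has valuation at most $q^{4e+2}v(t')$. Hence $v(t)\le q^{4e+2}v(t')$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmIII}}\label{Sec:ProofIII}
We use the following result of Varshavsky \cite[Theorem 2.1.3]{Varshavsky}. A correspondence $(c_1,c_2)$ is \emph{contracting} near a closed subscheme $Z$ with ideal $\mathcal I$ if $c_1^*\mathcal I\subset c_2^*\mathcal I$ and $c_1^*\mathcal I^l\subset c_2^*\mathcal I^{l+1}$ for some $l$. In this case, every connected component of the fixed locus that meets $Z$ lies over $Z$, and its local term in the Lefschetz--Verdier formula can be computed after restriction to $Z$.

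\begin{proof}[Proof of Theorem \ref{ThmIII}]
By Corollary \ref{Cor:Sum}, it suffices to consider $N_\lambda$. Let $\nu=a\lambda+u$, where $a\in\Z$ and $u\in X_*$ satisfy
\begin{equation}\label{Eq:Cone}
a\ge4n|u|+3 .
\end{equation}
Then $\nu$ is regular dominant and $\nu-\lambda$ is monotone, so $f_\nu$ factors through Frobenius.

A power of $\prod_{i,j}\Ha_{ij}$ descends to $S_k$ and defines a Cartier divisor $Z$ with complement $C$. Consider the normalisation of the closure of the graph of $f_\nu$ in $S_k\times S_k$. Let $c_2$ be its projection to the source and $c_1$ its projection to the target. Since $f_\nu$ is finite, $c_1^{-1}(C)=c_2^{-1}(C)$. The map $f_\lambda$ multiplies the valuations of the Hasse invariants by $q$. Applying Lemma \ref{Lem:Hasse} to the perfections of the local rings in codimension one, we find
\[
c_1^*Z\ \geq\ q^{a-4n|u|-2}\,c_2^*Z\ \geq\ 2\,c_2^*Z .
\]
So the correspondence is contracting near $Z$. It is also contracting near each fixed point in $C$, since it factors through Frobenius there.

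Push $\cL$ forward along the finite map $X\to C$, extend it by zero to the proper scheme $S_k$, and apply the Lefschetz--Verdier formula. The local terms along $Z$ vanish, and those in $C$ are the traces on the stalks. By Proposition \ref{Prop:Points}, their sum is $N_\lambda(\nu)$.

Finally, let $\cC_\lambda$ be the set of $\nu$ such that $|\nu-t\lambda|<t/(8n)$ for some real $t>0$. Taking $a=\lfloor t\rfloor$, we see that \eqref{Eq:Cone} holds far out in $\cC_\lambda$. This cone depends only on $G$ and $\lambda$.
\end{proof}

\section{Base change}\label{Sec:BC}

\subsection{Statement}

\begin{Thm}\label{Thm:BC}
Let $\pi$, $p$ and $\chi$ be as in Theorem \ref{ThmI}. For every sufficiently large prime $r$, there are a cyclic field $F$ of degree $r$ in which $p$ is inert, and a cuspidal representation $\Pi$ of $G(\A_F)$ of weight $\xi^{\otimes r}$, such that $\Pi$ has Iwahori-fixed vectors at $p$ and Satake parameter $\chi^r$.
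\end{Thm}

\subsubsection{}
Choose a finite set $\mathcal B$ of primes, not containing $p$, outside which $G$ has a reductive model $\mathcal G$ and $\pi$ has $\mathcal G(\Z_v)$-fixed vectors. Choose subgroups $K_v$ for $v\in\mathcal B$ that fix a vector of $\pi$ and make the level small. We include in $\mathcal B$ a prime $v_1$, as follows. If $\pi$ has a supercuspidal component, then $\pi_{v_1}$ is such a component. Otherwise $G$ is split at $v_1$ and $K_{v_1}$ is hyperspecial.

Let $r>\max(p,\operatorname{rank}G+1)$ be prime. Choose a prime $v_0\notin\mathcal B\cup\{p\}$ that splits completely in $\Q(\mu_r,\mathcal B^{1/r})$ but not in $\Q(\mu_r,p^{1/r})$. Let $F\subset\Q(\mu_{v_0})$ be the subfield of degree $r$, and let $\theta$ generate its Galois group. Then $F$ is totally real, split at $\mathcal B$, inert at $p$, and ramified only at $v_0$.

Put $F_v=F\otimes\Q_v$. For $v\in\mathcal B$ let $K_{F,v}=K_v^r$. Let $K_{F,v_0}$ be the kernel of reduction of $\mathcal G(\cO_{F_{v_0}})$ to the residue field. For the other $v\ne p$ let $K_{F,v}=\mathcal G(\cO_{F_v})$. In all cases let $K_v$ be the group of $\theta$-invariants. We give all these groups volume $1$.

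\subsection{Matching of conjugacy classes}
If $T$ is a torus of dimension $\operatorname{rank}G$, then the Galois group $\Delta$ of its splitting field has order prime to $r$.

\begin{Lem}\label{Lem:Tori}
For such a torus over $\Q$ or $\Q_v$, the group $H^1(\langle\theta\rangle,T(F))$, respectively $H^1(\langle\theta\rangle,T(F_v))$, is trivial. If $T$ is anisotropic over $\Q$, then an element of $T(\Q)$ that is a norm from every $T(F_v)$ is a norm from $T(F)$.
\end{Lem}
\begin{proof}
The first groups are killed by $r$, and they embed in Galois cohomology groups killed by $|\Delta|$. For the second claim it suffices to show that $\hat H^{-1}(\langle\theta\rangle,T(\A_F)/T(F))=0$. After localising at $r$, taking $\Delta$-invariants is exact. So the Tate--Nakayama theorem for $\Delta\times\langle\theta\rangle$ identifies this group with $\hat H^{-3}(\langle\theta\rangle,X_*(T)^\Delta)$, and $X_*(T)^\Delta=0$.
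\end{proof}

Fix a regular dominant $\nu$, and let $v$ be a prime that does not split in $F$. Let $\cE$ be a $G$-torsor over $\Q_v$, let $T\subset\operatorname{Aut}(\cE)$ be a maximal torus, and let $\gamma\in T(\Q_v)$. We call $\gamma$ \emph{admissible} if
\begin{itemize}
\item[--] for inert $v\neq p$, it lies in a compact subgroup;
\item[--] for $v=v_0$, it is topologically unipotent;
\item[--] for $v=p$, the torus is split and $\gamma$ has valuation conjugate to $r\nu$.
\end{itemize}
For $v\ne p$ and $\delta\in T(F_v)$, let $\mathcal Y_\gamma$ be the set of fixed points of $\gamma$ on $\cE(\Q_v)/K_v$, and $\mathcal Y_{\delta\theta}$ the set of fixed points of $\delta\theta$ on $\cE(F_v)/K_{F,v}$. For $v=p$ we use the Iwahori subgroups, and we ask instead that the point be moved to relative position $r\nu$, respectively $\nu$.

\begin{Lem}\label{Lem:Local}
An admissible $\gamma$ is the norm of some $\delta\in T(F_v)$. For every such $\delta$ there is a $T(\Q_v)$-equivariant bijection $\mathcal Y_\gamma\simeq\mathcal Y_{\delta\theta}$.
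\end{Lem}
\begin{proof}
By Lemma \ref{Lem:Tori}, it suffices to treat one $\delta$.

Let $v=p$. The norm is surjective on units, so $\delta$ exists. By Lemma \ref{Lem:NormalForm} and Hilbert's Theorem 90, both sets are principal homogeneous under $T(\Q_p)/T(\Z_p)=T(\Fp)/T(\cO)$.

Let $v=v_0$. Take for $\delta$ the topologically unipotent $r$th root of $\gamma$. The closed group generated by $\delta\theta$ is then generated by $\gamma$ and $\theta$. Since $K_{F,v_0}$ is a pro-$v_0$ group, the fixed points of $\theta$ on $\cE(F_v)/K_{F,v}$ are $\cE(\Q_v)/K_v$.

In the remaining case we follow \cite{KottwitzBC}. Let $\sigma$ be the Frobenius of the completed maximal unramified extension $\breve\Q_v$, and suppose that $\theta=\sigma^j$ on $F_v$. Put $\mathcal Y=\cE(\breve\Q_v)/\mathcal G(\breve\Z_v)$. By Lang's theorem, $\mathcal Y_\gamma$ and $\mathcal Y_{\delta\theta}$ are the fixed sets in $\mathcal Y$ of the groups $\langle\gamma,\sigma\rangle$ and $\langle\sigma^r,\delta\sigma^j\rangle$.

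Choose integers with $br-aj=1$ and with $a$ divisible by $|\Delta|$. Then $\gamma^a\sigma^r$ and $\gamma^b\sigma^j$ generate $\langle\gamma,\sigma\rangle$. Moreover, $\gamma^a$ lies in the connected N\'eron model of $T$. So Lang's theorem gives $c\in T(\breve\Q_v)$ with $c\gamma^a\sigma^rc^{-1}=\sigma^r$. Define $\delta\in T(\breve\Q_v)$ by $c\gamma^b\sigma^jc^{-1}=\delta\sigma^j$. It commutes with $\sigma^r$, so it lies in $T(F_v)$, and its norm is $\gamma^{br-aj}=\gamma$. Multiplication by $c$ is the required bijection.
\end{proof}

Let $\varphi_1$ be a smooth compactly supported function on $G(F_\infty\times F_{v_1})=G(\R\times\Q_{v_1})^r$. Let $f_1$ be its pushforward under multiplication, where the factors are ordered by $\theta$. Extend these to functions $\varphi_\nu$ on $G(\A_F)$ and $f_\nu$ on $G(\A)$, using $u_\nu$ and $u_{r\nu}$ at $p$, and the characteristic functions of $K_{F,v}$ and $K_v$ elsewhere.

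\begin{Prop}\label{Prop:Matching}
For $\nu$ far out in a suitable cone, we have
\[
\int_{G(F)\backslash G(\A_F)}\sum_{\delta\in G(F)}\varphi_\nu(g^{-1}\delta\theta(g))\,dg
=\int_{G(\Q)\backslash G(\A)}\sum_{\gamma\in G(\Q)}f_\nu(g^{-1}\gamma g)\,dg,
\]
and both sides converge absolutely.
\end{Prop}
\begin{proof}
Consider an element $\gamma$ that contributes on the right, or the element $\gamma=(\delta\theta)^r$ for a $\delta$ that contributes on the left. By Lemma \ref{Lem:NormalForm}, its centraliser is a torus $T$, and its valuation at $p$ is $r\nu$. At the other places its eigenvalues are bounded independently of $\nu$, and they are units away from $v_1$ and $\infty$. Galois acts on $X^*(T)$ through automorphisms of the root system. So if $T$ is isotropic, it has a non-trivial rational character from a fixed finite set. The product formula then puts $\nu$ within bounded distance of one of finitely many hyperplanes. We choose a cone of regular dominant elements whose closure meets these hyperplanes only at $0$. Far out in it, $T$ is anisotropic. Both sides are then finite sums of orbital integrals, twisted or not, multiplied by the covolumes of the centralisers.

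Let $\gamma$ contribute on the right. It is admissible at all non-split places. By Lemmas \ref{Lem:Tori} and \ref{Lem:Local}, it is the norm of some $\delta\in T(F)$, unique up to $\theta$-conjugacy. The twisted centraliser of $\delta$ is $T$. The orbital integrals agree by Lemma \ref{Lem:Local} at the non-split places, and by a change of variables at the split places. It remains to show that $\gamma\mapsto\delta$ is a bijection on the contributing classes.

If $\gamma$ and $\gamma'$ give the same class, then $\gamma'=g^{-1}\gamma g$ with $g\in G(F)$. The cocycle $g\theta(g)^{-1}$ lies in $T(F)$, so by Lemma \ref{Lem:Tori} we may take $g\in G(\Q)$. This proves injectivity.

Let $\delta$ contribute on the left. Conjugation by $\delta\theta$ descends $T$ to $\Q$, and $\gamma=(\delta\theta)^r\in T(\Q)$ satisfies the admissibility conditions. The existence part of Lemma \ref{Lem:Local} concerns only the torus, so $\gamma$ is the norm of some $\delta_1\in T(F)$. Then $\delta_1^{-1}\delta\theta$ has order $r$. It descends the trivial $G$-torsor over $F$ to a torsor $\cE$ over $\Q$, with $T\subset\operatorname{Aut}(\cE)$. This torsor is trivial at the split places. It is trivial at the other places by Lemma \ref{Lem:Local}, because $\mathcal Y_{\delta_1\theta}$ is not empty. By the Hasse principle $\cE$ is trivial. Hence $\delta$ is $\theta$-conjugate to an element of $T(F)$ for a $\Q$-torus $T\subset G$, which proves surjectivity.
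\end{proof}

\subsection{Cuspidal test functions}
Let $f_\xi$ be a $K_\infty$-finite Euler--Poincar\'e function for $\xi$ \cite{ClozelDelorme}. Since $\xi$ is regular, its trace on an irreducible unitary representation is a fixed non-zero constant on the discrete series of weight $\xi$, and is zero otherwise (see \cite[\S\S2, 3, 6]{ArthurL2}).

We recall the multiplier theorems of Arthur and Delorme \cite{ArthurPW,Delorme}. Let $\beta$ be the Laplace transform of a compactly supported $W$-invariant distribution on $X_*\otimes\R$, and let $f$ be a $K_\infty$-finite test function. Then there is a $K_\infty$-finite test function $\beta\star f$ that acts as $\beta(\Lambda')$ times $f$ on every representation of infinitesimal character $\Lambda'$. If the distribution is smooth, the same holds when $f$ is replaced by the projector onto finitely many $K_\infty$-types.

The last statement gives an $f_0$ that acts as a non-zero scalar on the $K_\infty$-types of $f_\xi$, in every representation of infinitesimal character $\Lambda$. We put
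\[
\varphi_\infty=f_\xi\otimes f_0\otimes\dots\otimes f_0 .
\]
Its pushforward has the same traces as $f_\xi$, up to a non-zero constant.

\begin{Prop}\label{Prop:Cuspidal}
There is a function $\varphi_1$ with the following properties.
\begin{enumerate}
\item The functions $\varphi_\nu$ and $f_\nu$ annihilate the orthogonal complements of the cusp forms.
\item The trace of $f_1$ on an irreducible unitary $\sigma_\infty\otimes\sigma_{v_1}$ vanishes unless $\sigma_\infty$ is a discrete series representation of weight $\xi$.
\item On the cuspidal representations of weight $\xi$ and of our level, the trace of $f_1$ takes only the values $0$ and $1$, and it takes the value $1$ on $\pi$.
\end{enumerate}
\end{Prop}
\begin{proof}
If $\pi_{v_1}$ is supercuspidal, take a multiple of $\varphi_\infty\otimes e^{\otimes r}$, where $e$ is a matrix coefficient that acts on $\pi_{v_1}$ as a projector of rank one.

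Suppose now that $\xi$ is generic. A representation of $G(F_\infty\times F_{v_1})$ that is unramified at $v_1$ has a parameter $y=(\Lambda_i,\chi_i)_{1\le i\le r}$, made of infinitesimal characters and Satake parameters. It is defined up to $W^{2r}$. Let $\mathcal M$ be the algebra spanned by the functions
\[
y\mapsto\prod_ie^{\langle\Lambda_i,a_i\rangle}\chi_i(b_i),\qquad a_i\in X_*\otimes\R,\quad b_i\in X_* .
\]
Its $W^{2r}$-invariant elements are multipliers, by the theorem above and the Satake isomorphism.

Write $\tau_i$ for the real places of $F$ and $\operatorname{ord}_i$ for its valuations above $v_1$. Let $\mathcal U$ be a subgroup of finite index in the totally positive units of $\cO_F[1/v_1]$. For a tuple $\underline\omega=(\omega_i,\omega_i')_i$ of elements of $\Omega$ that all have the same length, let $\mathcal Z_{\underline\omega}$ be the set of $y$ such that
\begin{equation}\label{Eq:Eisenstein}
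\prod_i\tau_i(z)^{\langle\Lambda_i,\omega_i\rangle}\chi_i(\omega_i')^{\operatorname{ord}_i(z)}=1\qquad\text{for all }z\in\mathcal U .
\end{equation}
Let $\mathcal Z$ be the union of these finitely many sets. It is stable under $W^{2r}$.

By Langlands' spectral decomposition, the complement of the cusp forms is a direct integral of constituents of representations induced from automorphic representations of Levi subgroups of maximal parabolics. Such a Levi subgroup has a rational central cocharacter $\omega$ that is a sum of distinct fundamental coweights. The central character of the inducing representation is trivial on $\omega(F^\times)$, and its conductor is bounded in terms of the level. So for small $\mathcal U$, every non-cuspidal parameter of our level over $F$ lies in $\mathcal Z$. Apply the same argument over $\Q$ to the norms of the elements of $\mathcal U$. After shrinking $\mathcal U$, we find that the diagonal image of every non-cuspidal parameter of our level over $\Q$ also lies in $\mathcal Z$.

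We claim that the diagonal parameter $y_\pi$ of $\pi$ does not lie in $\mathcal Z$. Otherwise, take absolute values in \eqref{Eq:Eisenstein}. By Dirichlet's unit theorem, the product formula is the only relation among the absolute values of the elements of $\mathcal U$. Therefore
\[
|\chi_1(\omega'_1)|=v_1^{-\langle\Lambda,\omega_1\rangle}.
\]
But $\pi_{v_1}$ is unitary and unramified, so the real part of its Satake parameter lies in the convex hull of $W\rho$. Hence $|\langle\Lambda,\omega_1\rangle|\le\|\rho\|\,\|\omega_1\|$, which contradicts genericity.

Multiplying one equation \eqref{Eq:Eisenstein} for each $\underline\omega$, we get an element of $\mathcal M$ that vanishes on $\mathcal Z$ but not at $y_\pi$. Some elementary symmetric function $\beta$ of its $W^{2r}$-translates has the same two properties. There are only finitely many cuspidal representations of weight $\xi$ and of our level over $\Q$. After multiplying $\beta$ by a spherical Hecke operator, we may assume that it vanishes at those of their diagonal parameters that differ from $y_\pi$. A multiple of $\beta\star(\varphi_\infty\otimes1_{K_{F,v_1}})$ then has the required properties.
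\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:BC}]
Take $\varphi_1$ as in Proposition \ref{Prop:Cuspidal}. An operator with cuspidal image is of trace class, and its trace is the integral of its kernel over the diagonal (see \cite[Chapter 1, \S2]{AC}). So Proposition \ref{Prop:Matching} equates the $\theta$-twisted trace of $\varphi_\nu$ and the trace of $f_\nu$ on the two spaces of cusp forms.

Divide both traces by $q^{\langle\rho,\nu\rangle}=p^{\langle\rho,r\nu\rangle}$. By Proposition \ref{Prop:Cuspidal}(2) and (3), the second trace becomes a finite sum of characters of $\nu$ with positive coefficients. One of these characters is a $W$-conjugate of $\chi^r$.

Only $\theta$-stable representations $\Pi$ contribute to the first trace. For these, $\Pi_\infty\otimes\Pi_{v_1}=\sigma^{\otimes r}$, and the twisted trace of $\varphi_1$ is a multiple of $\tr\sigma(f_1)$. So $\Pi$ has weight $\xi^{\otimes r}$, and there are finitely many such $\Pi$ of our level. Since $\theta$ commutes with the $u_\nu$ and has finite order, the first trace becomes a linear combination of $W$-conjugates of the Satake parameters of these $\Pi$. The theorem follows from Lemma \ref{Lem:Indep}.
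\end{proof}

\section{Proof of the main theorems}\label{Sec:Main}

\subsection{Fields of large degree}
Over fields of large degree, regularity of the weight is enough.

\begin{Thm}\label{Thm:LargeDegree}
There is an integer $r_0$, depending only on $G$, with the following property. Let $F$ be totally real of degree $r>r_0$, with $p$ inert. Let $\Pi$ be a discrete automorphic representation of $G(\A_F)$ of regular weight, with Iwahori-fixed vectors and Satake parameter $\chi$ at $p$. Then $\chi(\nu)^2$ is a Weil $q$-number for every $\nu\in X_*$.
\end{Thm}
\begin{proof}
Every cone of dominant elements contains separating elements in each class modulo $2X_*$. We can therefore choose a separating $\lambda_e$ in each class $e\in X_*/2X_*$, one class after the other, inside the intersection of the cones $\cC_{\lambda_{e'}}$ already chosen. The cones $\cC_{\lambda_e}$ then have a non-empty intersection $\cC$. For each $e$, choose also a finite set $Q_e\subset\cC_{\lambda_e}$ of separating elements of class $e$ that generates a group containing $2X_*$. Let $r_0$ be the largest of the $r_\lambda$ for these finitely many $\lambda$.

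Let $r>r_0$, and choose a small level $K^p$ at which $\Pi$ has fixed vectors. Let $\eps$ be a type, with sum $e$. By Theorem \ref{ThmIII}, far out in $\cC_{\lambda_e}$ we have
\[
N_\eps(\nu)=\sum_\psi m_\psi\,\psi(\nu),
\]
where $\psi$ runs over finitely many distinct characters of $X_*$ and the $m_\psi$ are non-zero integers.

Let $\lambda\in Q_e$. Theorem \ref{ThmIII} gives a second expression of this kind far out in $\cC_\lambda$. By Section \ref{Sec:Frobenius}, the value at $\lambda$ of each character in it is a Weil $q$-number. The cones $\cC_\lambda$ and $\cC_{\lambda_e}$ both contain $\lambda$, so the two expressions coincide by Lemma \ref{Lem:Indep}. Thus $\psi(\lambda)$ is a Weil $q$-number for all $\lambda\in Q_e$. Weil $q$-numbers form a group, so $\psi(2\nu)$ is a Weil $q$-number for all $\nu\in X_*$.

By Lemma \ref{Lem:Types}, far out in $\cC$ the function $N(\nu)$ is a linear combination of characters with this property. By Proposition \ref{Prop:Arthur}, it is also a non-zero multiple of a sum of characters with positive coefficients. One of the latter is $q^{\langle\rho,\nu\rangle}\chi'(\nu)$, where $\chi'$ is $W$-conjugate to $\chi$. We conclude by Lemma \ref{Lem:Indep}.
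\end{proof}

\subsection{Proof of Theorem \ref{ThmI}}\label{Sec:ProofI}
Apply Theorem \ref{Thm:BC} with $r>r_0$, and then apply Theorem \ref{Thm:LargeDegree} to $\Pi$. We find that $\chi(\nu)^{2r}$ is a Weil $p^r$-number. Hence $\chi(\nu)^2$ is a Weil $p$-number. \qed

\subsection{Proof of Theorem \ref{ThmII}}\label{Sec:ProofII}
Write $|\chi(\nu)|=p^{\langle y,\nu\rangle}$. By Theorem \ref{ThmI}, we have $y\in\frac14X^*$. Since $\pi_p$ is unitary and unramified, we have $\|y\|\le\|\rho\|$ and $\bar\chi^{-1}=w\chi$ for some $w\in W$. Therefore
\begin{equation}\label{Eq:Hermitian}
(w\chi)(\nu)=\chi(\nu)\,p^{-2\langle y,\nu\rangle}\qquad\text{for all }\nu\in X_* .
\end{equation}
The exponents $2\langle y,\nu\rangle$ are rational, so the $p$-adic valuation of the last factor is $-2\langle y,\nu\rangle$. If $z$ is the slope of $\pi_p$, we get $wz=z-2y$.

If $w\ne1$, then the segment from $z$ to $wz$ crosses a root hyperplane, and both of its ends have distance greater than $\|\rho\|$ from that hyperplane. This gives $\|2y\|>2\|\rho\|$, which is impossible. So $w=1$ and $y=0$, and $\pi_p$ is tempered. For the last assertion, note that $\Omega$ contains the coroots, so a generic $\Lambda$ has distance greater than $\|\rho\|$ from all root hyperplanes. \qed

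\begin{Rem}
There are only finitely many equations \eqref{Eq:Hermitian} with $y\ne0$. So for fixed $p$, the non-tempered Satake parameters of all the representations in Theorem \ref{ThmI}, of all weights and levels, lie in one explicit proper Zariski closed subset of the dual torus.
\end{Rem}

\end{document}
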